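\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\grp}[1]{\langle #1 \rangle}
\newcommand{\op}[2]{\mathrm{O}_{#1}(#2)}
\newcommand{\res}[2]{\mathrm{O}^{#1}(#2)}
\newcommand{\norm}[2]{\mathrm{N}_{#1}(#2)}
\newcommand{\cent}[2]{\mathrm{C}_{#1}(#2)}
\newcommand{\vst}[2]{G_{#1}^{[#2]}}
\newcommand{\dist}{\operatorname{dist}}

\title{Semiprimitive groups are graph-restrictive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite semiprimitive permutation group is graph-restrictive. This establishes the PSV Conjecture, and with it the conjectures of Weiss and Praeger. Our bound on the order of a vertex stabiliser is quasi-polynomial in the order of the local action. We also obtain a bound without assuming vertex-transitivity, which proves the Goldschmidt--Sims Conjecture on locally primitive graphs. The proof combines the amalgam method with an averaging argument and does not use the Classification of Finite Simple Groups.
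\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Tutte \cite{Tutte1,Tutte2}, a vertex stabiliser in an arc-transitive group of automorphisms of a finite connected cubic graph has order at most 48. Giudici and Morgan \cite{GM1} showed that there is still a bound when the group induced on the neighbours of a vertex is the Frobenius group $3^n{:}2$ of degree $3^n$. In this paper we determine exactly which local actions force such a bound.

Let $\Gamma$ be a connected, locally finite, simple graph and let $G$ be a group of automorphisms of $\Gamma$ whose vertex stabilisers $G_x$ are finite. The \emph{local action} at $x$ is the permutation group $G_x^{\Gamma(x)}$ that $G_x$ induces on the neighbourhood $\Gamma(x)$. The pair $(\Gamma,G)$ is \emph{locally} $L$ if $G$ is vertex-transitive and the local action is permutation isomorphic to $L$. As in \cite{verret}, a finite permutation group $L$ is \emph{graph-restrictive} if $|G_x|$ is bounded over all locally $L$ pairs. A permutation group is \emph{semiprimitive} if it is transitive and each of its normal subgroups is transitive or semiregular. Primitive, quasiprimitive, regular and Frobenius groups all have this property. Logarithms are to the base 2 throughout.

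\begin{thm}
\label{mainthm}
Every finite semiprimitive group is graph-restrictive. More precisely, there is an absolute constant $C$ such that, if $L$ is a nontrivial finite semiprimitive group and $(\Gamma,G)$ is locally $L$, then
$$\log|G_x|\leqslant C(\log|L|)^{24}$$
for every vertex $x$.
\end{thm}

Weiss \cite{weisscon} conjectured in 1978 that primitive groups are graph-restrictive, and Praeger \cite{praeger} conjectured the same for quasiprimitive groups. Poto\v{c}nik, Spiga and Verret \cite[Theorem 4]{PSV} proved that a transitive graph-restrictive group must be semiprimitive, and their PSV Conjecture \cite[Conjecture 3]{PSV} asserts the converse. Theorem~\ref{mainthm} settles all three conjectures.

\begin{cor}
\label{cor:psv}
A finite transitive permutation group is graph-restrictive if and only if it is semiprimitive.
\end{cor}

The intransitive graph-restrictive groups are the semiregular ones \cite{SV}, so all graph-restrictive groups are now known.

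Vertex-transitivity is needed only for the shape of the bound in Theorem~\ref{mainthm}. We call $(\Gamma,G)$ \emph{locally semiprimitive} if the local action at every vertex is semiprimitive. In this case $G$ is transitive on edges, but it may have two orbits on vertices, with different local actions.

\begin{thm}
\label{mainthm2}
There is an absolute constant $C$ such that, if $(\Gamma,G)$ is locally semiprimitive and every vertex has valency at most $d$, then $\log|G_x|\leqslant Cd^{72}$ for every vertex $x$.
\end{thm}

An amalgam $P_1\geqslant B\leqslant P_2$ is \emph{faithful} if no nontrivial subgroup of $B$ is normal in both $P_1$ and $P_2$.

\begin{cor}
\label{cor:gs}
For each $d$ there are only finitely many isomorphism classes of faithful amalgams $P_1\geqslant B\leqslant P_2$ of finite groups in which each $P_i$ induces a semiprimitive group of degree at most $d$ on the cosets of $B$.
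\end{cor}

The case where $B$ is maximal in both $P_1$ and $P_2$ is the Goldschmidt--Sims Conjecture on locally primitive graphs. It grew out of Goldschmidt's treatment \cite{gold} of the case $|P_1:B|=|P_2:B|=3$; see \cite{fan,PT} for later work. Morgan, Spiga and Verret \cite{MSV} showed that there is no bound for a pair of nontrivial transitive local actions unless both are semiprimitive, so here too the hypothesis is best possible.

Earlier results on these conjectures restrict either the local action or the group $G$. The Weiss Conjecture was proved for 2-transitive groups by Trofimov and Weiss (see \cite[Theorem 1.4]{trofweiss}), and for affine groups by Weiss \cite{weissp} and Spiga \cite{spigaCGT}. Trofimov \cite{trof} confirmed it for all primitive groups other than those of almost simple or product action type. Praeger, Pyber, Spiga and Szab\'o \cite{PPSS} obtained a bound for finite graphs that depends also on the largest alternating section of $G$. Among imprimitive groups, the known cases include the dihedral groups of odd degree \cite{sami}, the groups $3^n{:}2$ \cite{GM1}, the semiprimitive groups of degree coprime to six with a regular normal nilpotent subgroup \cite{GM2}, and further families in \cite{verret,PSV,GM3}. For the groups they cover, many of these papers give much sharper bounds than ours.

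Like \cite{GM1}, we use the amalgam method \cite{gold}, \cite[10.3]{KS}: we attach a subgroup $Z_u$ to each vertex $u$ and bound the associated critical distance $b$. We do not, however, analyse $Z_u$ as a module. We first use a Thompson--Wielandt theorem to show that $\log|G_x|$ is at most linear in $b$. Next we consider the set $S$ of nontrivial elements of the groups $Z_u$ along a critical path. This set generates a nonabelian group, while disjoint conjugates of $S$ by short elements of $G$ commute with each other. Hence there are few pairwise disjoint conjugates of this kind. If $b$ is large, this yields a probability measure on $G\setminus\{1\}$ that is almost invariant under conjugation and gives much of its mass to a small subgroup. From the measure we extract a nontrivial subgroup that is normal in two adjacent vertex stabilisers, which is impossible.

The last step is in the spirit of the measuring argument of Chermak and Delgado \cite{CD}. The search for disjoint conjugates can be seen as a quantitative form of Neumann's separation lemma \cite{neumann}, and random walks are used for a related purpose in \cite{GMT}.

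\section{Preliminaries}

By a \emph{measure} on a group we mean a finitely supported probability measure. Our first proposition will be used to pass from an almost invariant measure to an invariant subgroup.

\begin{prop}
\label{prop:measuring}
Let $\mu$ be a measure on a group $G$ and let $n$ be a positive integer. For each finite subgroup $V$ of $G$ put
$$\theta(V)=\mu(V)-\sqrt{\frac{\log|V|}{n}}.$$
If $V$ and $W$ are distinct subgroups that normalise each other and $|V|=|W|\leqslant 2^n$, then
$$\theta(VW)+\theta(V\cap W)\geqslant\theta(V)+\theta(W)+\frac{1}{4n^2}.$$
\end{prop}
\begin{proof}
As $V\cup W\subseteq VW$, we have $\mu(VW)+\mu(V\cap W)\geqslant\mu(V)+\mu(W)$. Put $s=\log|V|$ and $j=\log|V:V\cap W|$. Then $1\leqslant j\leqslant s\leqslant n$, $\log|VW|=s+j$ and $\log|V\cap W|=s-j$. For $0\leqslant a\leqslant 1$ we have
$$(\sqrt{1+a}+\sqrt{1-a})^2=2+2\sqrt{1-a^2}\leqslant 4-a^2\leqslant(2-a^2/4)^2.$$
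Taking $a=j/s$ gives
$$\sqrt{s+j}+\sqrt{s-j}\leqslant 2\sqrt s-\frac{j^2}{4s^{3/2}}\leqslant 2\sqrt s-\frac{1}{4n^{3/2}},$$
and the result follows on dividing by $\sqrt n$.
\end{proof}

The next proposition produces almost invariant measures. It rests on the standard observation that a random walk which spreads slowly gives rise to an almost invariant function. For subsets $S$ and $D$ of a group we write $S^D=\{g^{-1}sg\mid s\in S,\ g\in D\}$.

\begin{prop}
\label{prop:averaging}
Let $H_1$ and $H_2$ be finite subgroups of a group $G$, let $r>t\geqslant 1$ be integers and let $D=H_1H_2H_1\cdots$, with $r$ factors. Suppose that $S$ and $T$ are finite subsets of $G$ such that $2|S|^2|T|\leqslant 2^t$ and $S^g\cap T\neq\varnothing$ for all $g\in D$. Then there are a measure $\mu$ supported on $S^D$ and a subset $A$ of $S^D$ with the following properties.
\begin{itemize}
\item[(a)] $|\mu(X^h)-\mu(X)|\leqslant 4\sqrt{t/r}$ for all $X\subseteq G$ and all $h\in H_1\cup H_2$.
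\item[(b)] $|A|\leqslant 2^t$, $\mu(A)\geqslant 1/2$, and $A$ is invariant under conjugation by one of $H_1$ and $H_2$.
\end{itemize}
\end{prop}
\begin{proof}
Set $H_i=H_{i-2}$ for $i>2$. Choose $s\in S$ and $h_i\in H_i$ uniformly and independently at random, and for $0\leqslant i\leqslant r$ let $f_i(z)$ be the probability that $s^{h_1\cdots h_i}=z$. For a finitely supported real function $f$ on $G$ and $h\in G$, write $\|f\|^2=\sum_z f(z)^2$ and $(hf)(z)=f(z^h)$. Then
$$f_{i+1}=\frac1{|H_{i+1}|}\sum_{h\in H_{i+1}}hf_i$$
is the orthogonal projection of $f_i$ onto the space of $H_{i+1}$-invariant functions. Hence
\begin{equation}
\label{eq:pyth}
\|f_i\|^2=\|f_{i+1}\|^2+\|f_i-f_{i+1}\|^2.
\end{equation}
By hypothesis $\sum_{z\in T}f_r(z)\geqslant 1/|S|$. The Cauchy--Schwarz inequality and \eqref{eq:pyth} therefore give
$$1\geqslant\|f_1\|^2\geqslant\dots\geqslant\|f_r\|^2\geqslant\frac1{|S|^2|T|}\geqslant 2^{1-t}.$$
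So there is an $i$ with $1\leqslant i<r$ and
$$\|f_{i+1}\|^2/\|f_i\|^2\geqslant 2^{-(t-1)/(r-1)}\geqslant 2^{-t/r}\geqslant 1-t/r.$$
Put $f=f_i$ and $\varepsilon=\sqrt{t/r}$. By \eqref{eq:pyth} we have $\|f-f_{i+1}\|\leqslant\varepsilon\|f\|$. Since $f$ is $H_i$-invariant and $f_{i+1}$ is $H_{i+1}$-invariant, it follows that $\|hf-f\|\leqslant 2\varepsilon\|f\|$ for all $h\in H_1\cup H_2$.

Let $\mu$ give mass $f(z)^2/\|f\|^2$ to $z$. This measure is supported on $S^D$. For $X\subseteq G$ and $h\in H_1\cup H_2$, the Cauchy--Schwarz inequality gives
$$|\mu(X^h)-\mu(X)|\leqslant\frac{1}{\|f\|^2}\sum_z|f(z^h)^2-f(z)^2|\leqslant\frac{\|hf-f\|\,\|hf+f\|}{\|f\|^2}\leqslant 4\varepsilon,$$
which is (a). For (b) take $A=\{z\mid f(z)\geqslant\|f\|^2/2\}$, an $H_i$-invariant subset of $S^D$. As $\sum_z f(z)=1$, we have $|A|\leqslant 2/\|f\|^2\leqslant 2^t$ and $\mu(G\setminus A)\leqslant\frac12\sum_z f(z)=\frac12$.
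\end{proof}

For a finite group $H$ and a prime $p$, we write $\op{p}{H}$ for the largest normal $p$-subgroup and $\res{p}{H}$ for the smallest normal subgroup of $p$-power index. A \emph{component} of $H$ is a quasisimple subnormal subgroup, and $\mathrm E(H)$ is the subgroup generated by the components. We need two standard facts, for which see \cite[Section 6.5]{KS}.

\begin{lem}
\label{lem:components}
Let $H$ be a nontrivial finite group.
\begin{itemize}
\item[(a)] Either $\mathrm E(H)\neq1$ or $\op{p}{H}\neq1$ for some prime $p$.
\item[(b)] If $K$ is a component of $H$ and $N\trianglelefteq H$, then $K\leqslant N$ or $[K,N]=1$.
\end{itemize}
\end{lem}

\section{Amalgam method}

We prove Theorems~\ref{mainthm} and~\ref{mainthm2} together. Let $(\Gamma,G)$ be locally semiprimitive and let $d$ be the largest valency of $\Gamma$. Replacing $\Gamma$ by its universal cover, and $G$ by the group of all lifts of its elements, changes neither the vertex stabilisers nor the local actions. So we take $\Gamma$ to be a tree. Since the local actions are transitive, any two vertices at even distance lie in the same orbit. If some vertex has valency less than two, then $\Gamma$ is a star or a single vertex, and $|G_x|\leqslant d!$ for all $x$. We therefore assume that every valency is at least two.

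For $i\geqslant0$ let $\vst{u}{i}$ be the group fixing every vertex at distance at most $i$ from $u$. Thus $\vst{u}{i}\trianglelefteq G_u=\vst{u}{0}$, and $\vst{w}{i+1}\leqslant\vst{u}{i}$ whenever $u$ and $w$ are adjacent. Our estimates are in terms of the integer
$$\ell=\begin{cases}\lceil 2\log|L|\rceil&\text{if $G$ is vertex-transitive with local action $L$,}\\ d^3&\text{if $G$ is not vertex-transitive.}\end{cases}$$
In both cases $2\leqslant\ell\leqslant d^3$ and $d\leqslant 2^\ell$, and $|G_u:\vst{u}{1}|\leqslant 2^\ell$ for all $u$. The orders of any two vertex stabilisers differ by a factor of at most $d$.

The first lemma is standard (compare \cite[Lemma 3.1]{GM1}). Semiprimitivity enters the proof only through part (b).

\begin{lem}
\label{lem:fund}
Let $\{x,y\}$ be an edge of $\Gamma$.
\begin{itemize}
\item[(a)] If $K\leqslant G_x\cap G_y$, and $\norm{G_u}{K}$ is transitive on $\Gamma(u)$ for both $u\in\{x,y\}$, then $K=1$.
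\item[(b)] If $N\trianglelefteq G_x$ and $N\cap G_y\not\leqslant\vst{x}{1}$, then $N$ is transitive on $\Gamma(x)$.
\end{itemize}
\end{lem}
\begin{proof}
In (a), connectivity shows that $\norm{G}{K}$ is transitive on edges, so $K$ fixes both ends of every edge. In (b), the group $N^{\Gamma(x)}$ is normal in $G_x^{\Gamma(x)}$ and is not semiregular.
\end{proof}

Next we need a Thompson--Wielandt theorem. For vertex-transitive groups it is due to Spiga \cite[Corollary 3]{spigaTW}, and versions without vertex-transitivity are given by van Bon \cite{vanbon}. We include the usual argument, in a form that covers both of our cases.

\begin{lem}
\label{lem:tw}
There are a vertex $x$ and a prime $p$ such that $|G_x:\op{p}{\vst{x}{1}}|\leqslant 2^\ell$.
\end{lem}
\begin{proof}
Let $\{x,y\}$ be an edge. We first show that, after interchanging $x$ and $y$ if necessary, there is a prime $p$ for which the normal subgroup
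$$M=\cent{G_y}{\vst{y}{1}/\op{p}{\vst{y}{1}}}$$
of $G_y$ is transitive on $\Gamma(y)$. This is clear if $\vst{y}{1}=1$. Otherwise, by Lemma~\ref{lem:components}(a), we can set either $R_u=\mathrm E(\vst{u}{1})$ for both $u\in\{x,y\}$, or $R_u=\op{p}{\vst{u}{1}}$ for both $u\in\{x,y\}$, in such a way that $R_y\neq1$. If $R_x\leqslant\vst{y}{1}$, then $R_x$ is normal in $\vst{y}{1}$ and so $R_x\leqslant R_y$. The same holds with $x$ and $y$ interchanged. Since $R_x\neq R_y$ by Lemma~\ref{lem:fund}(a), we may assume that $R_x\not\leqslant\vst{y}{1}$.

If $R_x=\mathrm E(\vst{x}{1})$, then some component of $G_x\cap G_y$ is not contained in $\vst{y}{1}$. By Lemma~\ref{lem:components}(b) it lies in $M$, for any choice of $p$. If $R_x=\op{p}{\vst{x}{1}}$, then $[R_x,\vst{y}{1}]\leqslant R_x\cap\vst{y}{1}\leqslant R_y$, so $R_x\leqslant M$. In either case $M$ is transitive by Lemma~\ref{lem:fund}(b).

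Now let $X=\vst{x}{1}\cap\vst{y}{1}$ if $G$ is vertex-transitive, and let $X=\vst{x}{2}$ otherwise. Then $X\trianglelefteq\vst{y}{1}$. The group $M$ normalises $X\op{p}{\vst{y}{1}}$, and hence it normalises
$$\res{p}{X\op{p}{\vst{y}{1}}}=\res{p}{X}.$$
If $G$ is vertex-transitive, then some $g\in G$ interchanges $x$ and $y$. This element normalises $X$, so $\res{p}{X}$ is normalised by $M^g$, which is transitive on $\Gamma(x)$. In the other case $\res{p}{X}$ is normalised by $G_x$. Thus $\res{p}{X}=1$ by Lemma~\ref{lem:fund}(a), and $X\leqslant\op{p}{\vst{x}{1}}$. Finally, $|G_x:X|$ is at most $|L|^2$ in the first case, and at most $d!\,((d-1)!)^d\leqslant d^{d^2}\leqslant 2^{d^3}$ in the second.
\end{proof}

The following lemma compares orders of subgroups with sizes of conjugacy classes.

\begin{lem}
\label{lem:centraliser}
Suppose that $z\in G_v\setminus\vst{v}{1}$ fixes a neighbour $w$ of $v$. Let $m\geqslant0$ and let $c$ be the number of conjugates of $z$ under $\vst{v}{m}$. Then $|\vst{w}{m+1}|\leqslant c^\ell$, and $|\vst{u}{m+2}|\leqslant c^\ell$ for every vertex $u$.
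\end{lem}
\begin{proof}
By Lemma~\ref{lem:fund}(b), the class $z^{G_v}$ generates a group that is transitive on $\Gamma(v)$. Let $X_v$ be a minimal subset of this class with the same property. When the elements of $X_v$ are adjoined one at a time, each reduces the number of orbits on $\Gamma(v)$. So $|X_v|\leqslant d-1$ and $|X_v|\leqslant\log|G_v^{\Gamma(v)}|$.

Let $U=\{v,w\}$ if $G$ is vertex-transitive, and let $U=\Gamma(w)$ otherwise. For each $u\in U\setminus\{v\}$ choose $g\in G$ with $v^g=u$ and set $X_u=X_v^g$. Then $X=\bigcup_{u\in U}X_u$ has at most $\ell$ elements. Each element of $X_u$ has $c$ conjugates under $\vst{u}{m}$, and $\vst{w}{m+1}\leqslant\vst{u}{m}$. Hence the centraliser of $X$ in $\vst{w}{m+1}$ has index at most $c^\ell$.

In both cases the orbit of $w$ under $\grp{X}$ contains every vertex at distance two from $w$, and therefore every vertex at even distance from $w$. An element of $G_w$ that centralises $X$ fixes all of these vertices. Each remaining vertex is the unique common neighbour of two of them, so such an element is trivial. Thus $|\vst{w}{m+1}|\leqslant c^\ell$. The last assertion holds because every vertex is in the orbit of $v$ or $w$, and $\vst{w}{m+1}$ contains both $\vst{v}{m+2}$ and $\vst{w}{m+2}$.
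\end{proof}

If $\vst{u}{1}=1$ for some $u$, then every vertex stabiliser has order at most $2^{2\ell}$ and both theorems hold. We assume from now on that this is not the case. Since the stabilisers are finite, we can define
$$b=\max\{i\geqslant0\mid\vst{u}{i+1}\neq1\text{ for every vertex }u\}\qquad\text{and}\qquad Z_u=\vst{u}{b}.$$
Then $\vst{u}{b+2}=1$ for some $u$, and so $\vst{u}{b+3}=1$ for all $u$. The case $k=b$ of the next proposition shows that it is enough to bound $b$.

\begin{prop}
\label{prop:growth}
For every vertex $u$ and every integer $k$ with $0\leqslant k\leqslant b$ we have
$$k/2\leqslant\log|\vst{u}{b-k}|\leqslant\ell^2(k+5).$$
\end{prop}
\begin{proof}
Let $w\in\Gamma(u)$ and $0\leqslant i\leqslant b$. We have $\vst{u}{i+2}\leqslant\vst{w}{i+1}\leqslant\vst{u}{i}\neq1$, and by Lemma~\ref{lem:fund}(a) these three groups are not all equal. So $|\vst{u}{i}:\vst{u}{i+2}|\geqslant2$, which gives the lower bound.

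For the upper bound, take $x$ and $p$ from Lemma~\ref{lem:tw} and put $Q=\op{p}{\vst{x}{1}}$. If $Q=1$ then $|G_u|\leqslant 2^{2\ell}$ and we are done. Otherwise let $z$ be a nontrivial element of the centre of $Q$. Then $z\in\vst{x}{a}\setminus\vst{x}{a+1}$ for some $a$ with $1\leqslant a\leqslant b+2$. So there is a vertex $v$ at distance $a$ from $x$ such that $z\in G_v\setminus\vst{v}{1}$, and $z$ fixes the neighbour $w$ of $v$ on the path to $x$.

Let $0\leqslant m\leqslant b$. The orbit of $x$ under $\vst{v}{m}$ has length at most $d^{\max(a-m,0)}\leqslant d^{b+2-m}$, and $z$ is centralised by the subgroup $Q$ of index at most $2^\ell$ in $G_x$. Hence $z$ has at most $2^{\ell(b+3-m)}$ conjugates under $\vst{v}{m}$. If $k\leqslant b-2$, the upper bound now follows from Lemma~\ref{lem:centraliser} with $m=b-k-2$. With $m=0$ the same lemma gives $\log|\vst{w}{1}|\leqslant\ell^2(b+3)$. Therefore
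$$\log|G_u|\leqslant\ell^2(b+3)+2\ell\leqslant\ell^2(b+4),$$
which covers $k\geqslant b-1$.
\end{proof}

\begin{lem}
\label{lem:smallclass}
Let $t$ be a positive integer with $3\ell t\leqslant b$. If $z\in\vst{u}{1}$ has at most $2^t$ conjugates in $G_u$, then $z\in\vst{u}{b-3\ell t}$.
\end{lem}
\begin{proof}
Suppose instead that $z\in\vst{u}{m}\setminus\vst{u}{m+1}$ with $1\leqslant m<b-3\ell t$. There is a vertex $v$ at distance $m$ from $u$ such that $z\in G_v\setminus\vst{v}{1}$, and $z$ fixes a neighbour of $v$. Since $\vst{v}{m}\leqslant G_u$, Lemma~\ref{lem:centraliser} gives $\log|\vst{u}{m+2}|\leqslant\ell t$. But $b-m-2\geqslant 3\ell t-1>2\ell t$, so Proposition~\ref{prop:growth} gives $\log|\vst{u}{m+2}|>\ell t$.
\end{proof}

If $Z_u\not\leqslant\vst{v}{1}$ then $\dist(u,v)\geqslant b$. We call $(u,v)$ a \emph{critical pair} if $Z_u\not\leqslant\vst{v}{1}$ and $\dist(u,v)=b$. By part (i) below, $b$ is the critical distance of the family $(Z_u)$ in the usual sense.

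\begin{prop}
\label{prop:critical}
Suppose that $b\geqslant1$.
\begin{itemize}
\item[(i)] There is a critical pair.
\item[(ii)] If $Z_u\not\leqslant\vst{v}{1}$, then the path from $u$ to $v$ contains vertices $w$ and $w'$ such that $\dist(w,w')\geqslant b$ and $1\neq[Z_w,Z_{w'}]\leqslant Z_w\cap Z_{w'}$.
\item[(iii)] If $(u,v)$ is a critical pair, then $[Z_u,Z_v]\neq1$.
\end{itemize}
\end{prop}
\begin{proof}
If there is no critical pair, then $Z_u=\vst{u}{b+1}\leqslant Z_w$ for all adjacent $u$ and $w$. By symmetry $Z_u=Z_w$, contrary to Lemma~\ref{lem:fund}(a). This proves (i).

For (ii), consider the ordered pairs $(w,w')$ of vertices on the path such that $Z_w\not\leqslant\vst{w'}{1}$, and choose one with $\dist(w,w')$ least. Then $\dist(w,w')\geqslant b$. Let $w''$ be the neighbour of $w'$ on the path to $w$. Minimality gives $Z_w\leqslant\vst{w''}{1}\leqslant G_{w''}\cap G_{w'}$, and in the same way $Z_{w'}\leqslant G_w$. So $Z_w$ and $Z_{w'}$ normalise each other, and $[Z_w,Z_{w'}]\leqslant Z_w\cap Z_{w'}$. Suppose that they commute. Then $\cent{G_{w'}}{Z_{w'}}$ contains $Z_w$, so it is transitive on $\Gamma(w')$ by Lemma~\ref{lem:fund}(b). It centralises the subgroup $\vst{w''}{b+1}$ of $Z_{w'}$, and this subgroup is normal in $G_{w''}$. Lemma~\ref{lem:fund}(a) now gives $\vst{w''}{b+1}=1$, against the definition of $b$.

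Part (iii) is the case $\dist(u,v)=b$ of (ii).
\end{proof}

\begin{thm}
\label{thm:b}
There is an absolute constant $C_0$ such that $b+5\leqslant C_0\ell^{22}$.
\end{thm}
\begin{proof}
Set
$$t=16\ell^2+\lceil 4\log(b+5)\rceil,\qquad n=54\ell^3t,\qquad r=400n^4t.$$
It suffices to prove that $b<5r$. Indeed, write $b+5=a\ell^{22}$ and suppose that $a\geqslant2$. Then $\log(b+5)\leqslant 23\ell^2\log a$, so $t\leqslant 109\ell^2\log a$. If $b<5r$, then
$$a\ell^{22}\leqslant 6r=2400\cdot54^4\,\ell^{12}t^5\leqslant 2400\cdot54^4\cdot109^5\,\ell^{22}(\log a)^5,$$
and this bounds $a$ by an absolute constant.

Suppose then that $b\geqslant 5r$. In particular
\begin{equation}
\label{eq:room}
\lceil b/2\rceil+2r<b\qquad\text{and}\qquad 3\ell t\leqslant 3\ell n\leqslant b-2.
\end{equation}
Let $\gamma$ be the path joining a critical pair. Let $x$ be a vertex of $\gamma$ at distance at most $\lceil b/2\rceil$ from each end, and let $y$ be a neighbour of $x$. Put
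$$S=\bigcup_{w\in\gamma}Z_w\setminus\{1\}\qquad\text{and}\qquad D=G_xG_yG_x\cdots\quad(r\text{ factors}).$$
The group $\grp{S}$ is nonabelian by Proposition~\ref{prop:critical}(iii), and $|S|\leqslant(b+1)2^{5\ell^2}$ by Proposition~\ref{prop:growth}. An element of $G_y$ moves $x$ a distance of at most two, so $\dist(x,x^g)\leqslant r$ for all $g\in D$.

\begin{claim}
\label{cl:support}
We have $S^D\subseteq\vst{x}{2}\leqslant\vst{x}{1}\cap\vst{y}{1}$.
\end{claim}

For $g\in D$, the set $S^g$ consists of the nontrivial elements of the groups $Z_w$ with $w\in\gamma^g$. Each such $w$ satisfies $\dist(w,x)\leqslant\lceil b/2\rceil+r\leqslant b-2$ by \eqref{eq:room}, so $Z_w\leqslant\vst{x}{2}$.

\begin{claim}
\label{cl:commute}
If $g,h\in D$ and $S^g\cap S^h=\varnothing$, then $[\grp{S^g},\grp{S^h}]=1$.
\end{claim}

Let $u\in\gamma^g$ and $v\in\gamma^h$. Let $\alpha$, $\delta$ and $\beta$ be the paths from $u$ to $x^g$, from $x^g$ to $x^h$, and from $x^h$ to $v$, respectively. Then $\alpha\subseteq\gamma^g$ and $\beta\subseteq\gamma^h$. Since $\Gamma$ is a tree, the path from $u$ to $v$ is contained in $\alpha\cup\delta\cup\beta$.

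Suppose that $Z_u\not\leqslant\vst{v}{1}$. By Proposition~\ref{prop:critical}(ii) there are $w,w'\in\alpha\cup\delta\cup\beta$ with $\dist(w,w')\geqslant b$ and $Z_w\cap Z_{w'}\neq1$. Both $\alpha\cup\delta$ and $\delta\cup\beta$ have diameter at most $\lceil b/2\rceil+2r<b$. So one of $w$ and $w'$ lies in $\alpha$ and the other lies in $\beta$. But then $S^g$ meets $S^h$. Hence $Z_u\leqslant\vst{v}{1}$, and by symmetry $Z_v\leqslant\vst{u}{1}$. Therefore $[Z_u,Z_v]\leqslant Z_u\cap Z_v$, and this intersection is trivial because $S^g\cap S^h=\varnothing$.

\begin{claim}
\label{cl:T}
There is a subset $T$ of $G$ such that $2|S|^2|T|\leqslant 2^t$ and $S^g\cap T\neq\varnothing$ for all $g\in D$.
\end{claim}

Choose $g_1,\dots,g_N\in D$, with $N$ as large as possible, such that the sets $S^{g_i}$ are pairwise disjoint. Their union $T$ meets $S^g$ for every $g\in D$. By Claims~\ref{cl:support} and~\ref{cl:commute}, the groups $K_i=\grp{S^{g_i}}$ are pairwise commuting subgroups of $G_x$. Since $K_i$ is nonabelian, it is not contained in $K_1\cdots K_{i-1}$. Hence $2^N\leqslant|G_x|$, and Proposition~\ref{prop:growth} gives $N\leqslant\ell^2(b+5)$. Thus
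$$2|S|^2|T|=2N|S|^3\leqslant 2\ell^2(b+5)^4\,2^{15\ell^2}\leqslant 2^t,$$
which proves the claim.

\medskip

We can now apply Proposition~\ref{prop:averaging} with $H_1=G_x$ and $H_2=G_y$. Let $\mu$ and $A$ be the measure and the set that it provides. Then $\mu(\{1\})=0$, since $1\notin S^D$. By the choice of $r$ we also have
\begin{equation}
\label{eq:almost}
|\mu(X^h)-\mu(X)|\leqslant\frac1{5n^2}\qquad\text{for all }X\subseteq G\text{ and }h\in G_x\cup G_y.
\end{equation}
Define $\theta$ from $\mu$ and $n$ as in Proposition~\ref{prop:measuring}. For $u\in\{x,y\}$ let $\mathcal N_u$ be the set of normal subgroups of $\vst{u}{1}$, and choose $V\in\mathcal N_x\cup\mathcal N_y$ with $\theta(V)$ as large as possible.

\begin{claim}
\label{cl:size}
We have $1<|V|\leqslant 2^n$.
\end{claim}

The set $A$ has at most $2^t$ elements and is invariant under $G_u$ for some $u\in\{x,y\}$. It lies in $\vst{u}{1}$ by Claim~\ref{cl:support}. So Lemma~\ref{lem:smallclass} shows that $A$ is contained in $V_0=\vst{u}{b-3\ell t}$, and $V_0\in\mathcal N_u$ by \eqref{eq:room}. By Proposition~\ref{prop:growth},
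$$\log|V_0|\leqslant\ell^2(3\ell t+5)\leqslant 6\ell^3t=n/9.$$
Hence $\theta(V)\geqslant\theta(V_0)\geqslant\frac12-\frac13>0$. The claim follows, because $\theta$ vanishes on the trivial subgroup and is negative on subgroups of order greater than $2^n$.

\begin{claim}
\label{cl:normal}
If $u\in\{x,y\}$ and $V\in\mathcal N_u$, then $V\trianglelefteq G_u$.
\end{claim}

Suppose that $V^h\neq V$ for some $h\in G_u$. The groups $V^h$, $VV^h$ and $V\cap V^h$ all belong to $\mathcal N_u$. The choice of $V$, Claim~\ref{cl:size} and Proposition~\ref{prop:measuring} give
$$2\theta(V)\geqslant\theta(VV^h)+\theta(V\cap V^h)\geqslant\theta(V)+\theta(V^h)+\frac1{4n^2}.$$
As $|V^h|=|V|$, this says that $\mu(V)-\mu(V^h)\geqslant 1/(4n^2)$, contrary to \eqref{eq:almost}. This proves the claim.

\medskip

Finally, write $\{x,y\}=\{u,w\}$ with $V\in\mathcal N_u$. By Claims~\ref{cl:size} and~\ref{cl:normal}, $V$ is normal in $G_u$ and each of its elements has at most $2^n$ conjugates in $G_u$. So Lemma~\ref{lem:smallclass} and \eqref{eq:room} give
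$$V\leqslant\vst{u}{b-3\ell n}\leqslant\vst{u}{2}\leqslant\vst{w}{1}\leqslant G_u.$$
Hence $V\in\mathcal N_w$ as well, and Claim~\ref{cl:normal} shows that $V$ is normal in $G_w$. Now $V=1$ by Lemma~\ref{lem:fund}(a), which contradicts Claim~\ref{cl:size}. Therefore $b<5r$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{mainthm} and~\ref{mainthm2}]
By Proposition~\ref{prop:growth} and Theorem~\ref{thm:b}, every vertex $x$ satisfies
$$\log|G_x|\leqslant\ell^2(b+5)\leqslant C_0\ell^{24}.$$
Theorem~\ref{mainthm2} follows because $\ell\leqslant d^3$, and in particular every finite semiprimitive group is graph-restrictive. If $(\Gamma,G)$ is locally $L$ with $L$ nontrivial, then $\ell\leqslant 3\log|L|$, which gives the bound in Theorem~\ref{mainthm}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:psv} and~\ref{cor:gs}]
The first corollary combines Theorem~\ref{mainthm} with \cite[Theorem 4]{PSV}, which states that every transitive graph-restrictive group is semiprimitive. For the second, $P_1*_BP_2$ acts on a tree with an edge whose ends have stabilisers $P_1$ and $P_2$, and the local actions are the actions on the cosets of $B$ \cite[Chapter I, \S4]{serre}. The action on the tree is faithful because the amalgam is. So Theorem~\ref{mainthm2} bounds $|P_1|$ and $|P_2|$ in terms of $d$.
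\end{proof}

\begin{rem}
We have not tried to optimise the exponents 24 and 72. The complete bipartite graph $K_{d,d}$ shows that $|G_x|$ can be as large as $d!\,(d-1)!$. For a locally $L$ pair with $L$ semiprimitive, the proof gives $\vst{x}{m}=1$ for some $m=O((\log|L|)^{22})$. It does not decide whether $m$ can be chosen independently of $L$, as it can for the groups $3^n{:}2$, where $\vst{x}{4}=1$ by \cite{GM1}. Nor does it cover the non-geometric Goldschmidt--Sims Conjecture of \cite{PT}, in which the local actions are not assumed to be semiprimitive.
\end{rem}

\end{document}
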